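\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theor}{\hspace{1cm}{\sc Theorem}}[section]
\newtheorem{utver}[theor]{\hspace{1cm}{\sc Proposition}}
\newtheorem{sledst}[theor]{\hspace{1cm}{\sc Corollary}}
\newtheorem{lemma}[theor]{\hspace{1cm}{\sc Lemma}}
\theoremstyle{definition}
\newtheorem{defin}[theor]{\hspace{1cm}{\sc Definition}}
\newtheorem{exa}[theor]{\hspace{1cm}{\sc Example}}
\newtheorem*{rem}{\hspace{1cm}{\sc Remark}}
\newcommand{\gr}{\mathop{\rm gr}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\Sym}{\mathop{\rm Sym}\nolimits}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\PP{\mathbb P}
\def\HH{\mathbb H}
\def\OO{\mathcal O}
\def\KK{\mathcal K}
\def\EE{\mathcal E}

\begin{document}
\title{Purity of the discriminant of a minimal fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

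\begin{quote}
When are the singular members of a family of varieties cut out by a single equation? For a proper surjective morphism of smooth complex varieties, this is the classical problem of purity of the discriminant. The answer is positive for finite maps, for families of curves, for Lagrangian fibrations and for systems of Laurent equations with indeterminate coefficients, each time for a different reason. In general it is negative. We show that every failure of purity takes place in the stable base locus of the canonical class. In particular, if the canonical class, or the log canonical class of a normal crossing pair, is relatively semiample, then the discriminant is a hypersurface. This holds in all dimensions, with no assumption of flatness and no restriction on the singularities of the fibers. If the general fiber has a good minimal model, then purity can fail only along rational curves.

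The proof gives more. The critical covectors of such a morphism form a Lagrangian cone that is connected in codimension one. In the absence of a boundary, the morphism is flat over the smooth part of the reduced discriminant and submersive in the directions tangent to it, and its discriminant is contained in that of every family that rationally dominates it. We also obtain purity for systems of equations given by a vector bundle with semiample adjoint class, and for the bifurcation set of a dominant projection of a sch\"on variety, as conjectured by Esterov.
\end{quote}
{\scriptsize \tableofcontents}

\section{Introduction}

\subsection{Degenerate fibers}
All varieties are complex and irreducible. Let $f:X\to S$ be a proper surjective morphism of smooth varieties of dimensions $n$ and $m$. Let $D=\sum D_i$ be a simple normal crossing divisor on $X$, possibly empty, and let
$$\Delta=\sum a_iD_i,\qquad a_i\in\Q,\quad 0<a_i\leqslant1.$$
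The \textit{strata} of $X$ are the connected components of the sets $\bigcap_{i\in I}D_i\setminus\bigcup_{j\notin I}D_j$, including $X\setminus D$.

\begin{defin} A covector $\xi\in T^*_{f(x)}S$ is \textit{critical at} $x\in X$ if $f^*\xi$ vanishes at $x$ on the tangent space of the stratum through $x$. The point $x$ is \textit{critical} if some non-zero covector is critical at it. The \textit{discriminant} $B\subset S$ is the image of the set of critical points.
\end{defin}

The set $B$ is closed, and $B\ne S$ by generic smoothness. For $D=\varnothing$ it is the set of critical values of $f$. In general it is the Bertini discriminant of \cite[Definition 3.5]{Es}, which also records the singularities at infinity of the family $X\setminus D\to S$. By a \textit{hypersurface} we mean a closed subset of pure codimension one, possibly empty.

\begin{theor}\label{thpure} If $K_X+\Delta$ is semiample over $S$, then $B$ is a hypersurface.
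\end{theor}

The results of the introduction are proved in Section \ref{Sproofs}. Theorem \ref{thpure} applies, for instance, when $K_X$ is relatively ample, when $f$ is a Calabi--Yau fibration, and when $X$ is a projective manifold with semiample canonical class and $f$ is arbitrary. In all these cases, \textit{a morphism that is smooth over the complement of a subset of codimension two is smooth}.

Some assumption on $K_X$ is needed, even for flat families of surfaces of general type (Example \ref{exblow}). Smoothness of $X$ is needed too: the theorem fails for a total space with ample canonical class and a single terminal Gorenstein point (Example \ref{expf}).

\subsection{Base points and rational curves}
Theorem \ref{thpure} is a special case of a statement with no positivity hypothesis.

\begin{defin} A point $x\in X$ is \textit{free} if, for some $N>0$ with $N\Delta$ integral, the bundle $\OO_X(N(K_X+\Delta))$ has a section over the preimage of a neighborhood of $f(x)$ that does not vanish at $x$.
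\end{defin}

The free points form the complement of the relative stable base locus. The class $K_X+\Delta$ is semiample over $S$ exactly when all points are free.

\begin{theor}\label{thfree} If a critical point $x$ is free, then $f(x)$ lies on a component of $B$ of codimension one.
\end{theor}

The minimal model program turns this into a statement about curves.

\begin{sledst}\label{corrat} Let $f$ be projective and $D=\varnothing$. Assume that the components of a very general fiber are uniruled or have good minimal models.
\newline 1) If $K_X$ is nef over $S$, then $B$ is a hypersurface.
\newline 2) If $s\in B$ lies on no component of codimension one, then every critical point over $s$ lies on a rational curve contained in $f^{-1}(s)$.
\end{sledst}

The assumption on the general fiber is known in relative dimension at most three and for fibers of general type \cite{BCHM}. In general it follows from \cite{BDPP} together with abundance and the existence of minimal models, proofs of which have been announced in the preprints \cite{O1} and \cite{O2}. Granting these, purity holds for every projective surjective morphism of smooth varieties without rational curves in its fibers. None of our proofs uses these preprints.

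\subsection{Critical covectors}
Let $\Sigma=\Sigma(f)\subset T^*S$ be the set of pairs $(f(x),\xi)$ such that $\xi$ is critical at $x$. This closed cone contains the zero section, and its non-zero elements project onto $B$. It carries the same information as the higher discriminants of \cite{MS}.

\begin{theor}\label{thcone} Let $K_X+\Delta$ be semiample over $S$.
\newline 1) Every component of $\Sigma$ has dimension $m$ and is the conormal variety of a subvariety of $S$.
\newline 2) Every component of $\Sigma$ is joined to the zero section by a chain of components in which consecutive members meet in dimension $m-1$.
\end{theor}

Part 2 plays the role that the adjacency of essential facings \cite[Theorem 2.17]{Es} plays in the toric case. When there is no boundary, the critical covectors are controlled by the set $B$ alone.

\begin{theor}\label{thtang} Let $D=\varnothing$, and let $h\ne0$ be a regular function on $S$ that vanishes on $B$. If $\xi$ is critical at a free point $x$, then
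$$\xi=\lim_{j\to\infty}\lambda_j\,\frac{dh}{h}(p_j)$$
for some points $p_j\to f(x)$ with $h(p_j)\ne0$ and some complex numbers $\lambda_j\to0$. In particular, if $v$ is a vector field with $v(h)\in(h)$, then $v(f(x))$ lies in the image of $df_x$.
\end{theor}

\begin{sledst}\label{corflat} Let $D=\varnothing$, let $K_X$ be semiample over $S$, and let $s$ be a smooth point of the reduced hypersurface $B$. Then the image of $df_x$ contains $T_sB$ for every $x$ over $s$, and $f$ is flat over a neighborhood of $s$.
\end{sledst}

Thus, over the smooth part of $B$, the preimage of every transversal curve is smooth. For finite $f$ this is a case of Abhyankar's lemma.

\subsection{Birational invariance}
Among all smooth models of a family, the minimal ones have the smallest discriminant. More generally, we have the following.

\begin{theor}\label{thdom} Let $D=\varnothing$, and let $K_X$ be semiample over $S$. Let $f':X'\to S$ be a proper morphism from a smooth variety of any dimension, such that there is a dominant rational map $X'\dashrightarrow X$ over $S$. Then $\Sigma(f)\subset\Sigma(f')$. In particular, if $f'$ is smooth, then so is $f$.
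\end{theor}

Hence two smooth varieties that are birational over $S$, both with relatively semiample canonical class, have the same discriminant and the same critical covectors.

\subsection{Application to systems of equations}
Let $P$ be a smooth projective variety, stratified by a simple normal crossing divisor $D_P$. Let $\EE$ be a vector bundle on $P$ generated by a space of sections $V$. Call $v\in V$ \textit{degenerate} if its restriction to some stratum is not transversal to the zero section.

\begin{sledst}\label{corsys} If a general $v\in V$ has a zero, and $K_P+D_P+\det\EE$ is semiample, then the degenerate sections form a hypersurface in $V$.
\end{sledst}

On a toric variety $K_P+D_P=0$, so semiampleness is automatic. For a sum of line bundles with monomial spaces of sections, we recover the purity assertion of \cite[Theorem 1.4]{Es} for linearly independent supports; the other case of that theorem is the sparse resultant. Corollary \ref{corsys} also allows linear relations among the coefficients, as long as $V$ generates $\EE$, as well as non-split bundles and non-toric ambient spaces.

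The \textit{bifurcation set} of a morphism consists of the points of the target near which it is not a locally trivial fibration.

\begin{sledst}\label{corbif} 1) If $f$ is projective and $\omega_X(D)$ is generated by sections locally over $S$, then the bifurcation set of $X\setminus D\to S$ equals $B$ and is a hypersurface.
\newline 2) If the projection of a sch\"on subvariety of a complex torus along a subtorus is dominant, then its bifurcation set is a hypersurface.
\end{sledst}

Part 2 is the first assertion of \cite[Conjecture 1.17]{Es}; for a non-dominant projection the bifurcation set is simply the closure of the image. We do not address the second assertion, which concerns virtual Betti numbers.

\subsection{Relation to earlier work}
For $n=m$, purity goes back to van der Waerden, Zariski and Nagata. For proper equidimensional morphisms of smooth varieties it was a conjecture, sometimes attributed to Lang (see \cite{Mu}). Dolgachev \cite{Do}, Simha \cite{Si} and Ramanujam \cite{Ra} proved it in relative dimension one. A counterexample in relative dimension two is given in \cite{Ra}, and further ones in \cite{Mu}. Theorem \ref{thpure} shows that the conjecture holds for good minimal models. It contains the theorem on curves only for minimal families of positive genus. For bounds on the codimension of the critical locus in $X$, a different question, see \cite{Kal}.

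In higher relative dimension, the results known to us rely on special geometry. Ein \cite{Ein} showed that a projective manifold whose dual variety is not a hypersurface is covered by lines of negative adjoint degree. Hwang and Oguiso \cite[Proposition 3.1]{HO} proved purity for Lagrangian fibrations by integrating Hamiltonian vector fields. Esterov \cite{Es} treated systems of Laurent equations by combining tropical geometry with the fact that their singularities can be made isolated on a suitable stratum. Matsubara-Heo \cite{MH} proved purity of the locus where the Euler characteristic drops, for flat families of very affine local complete intersections. We know of no earlier proof of Theorem \ref{thpure} even for families of surfaces with ample canonical class.

The cohomology of the fibers does not detect $B$ in our generality. Multiple fibers of elliptic fibrations already show this for rational coefficients, and for general morphisms even the homotopy type may fail to detect singular fibers \cite{CKSW}. We therefore pass to cyclic covers. The construction of the cover, its comparison with $X$ through Koszul complexes, and the resulting upper bound (Proposition \ref{upper}) are due to Popa and Schnell \cite{PS14}, who built on Viehweg and Zuo \cite{VZ}; for a logarithmic version see \cite{Wei}. Lemma \ref{lconn} is a form of Hartshorne's connectedness theorem \cite{Har}. Our contribution is the matching lower bound (Proposition \ref{lower}), the two refinements in Sections \ref{Sdom} and \ref{Shyp}, and the deduction of purity.

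\subsection{Structure of the paper}
Section 2 recalls the Hodge theory that we need. In Section 3 we take a root $\tau$ of a log pluricanonical form $\sigma$ and attach to it a cone $\Lambda(\tau)\subset T^*S$. Purity follows from three properties of this cone.
\newline 1) It is contained in $\Sigma$, although the cover on which $\tau$ lives has many more singular fibers than $X$.
\newline 2) It contains every covector that is critical at a point where $\sigma$ does not vanish.
\newline 3) It is connected in codimension one.
\newline Section 4 assembles the proofs and gives the examples.

\section{Preliminaries from Hodge theory}
In Section \ref{Skos} we attach a graded module on $T^*S$ to a morphism with target $S$. In Section \ref{Shodge} we state the results of Saito that apply to it. In Section \ref{Sconn} we deduce connectedness for the supports of its elements of degree zero.

In Sections 2 and 3, the variety $S$ is affine and has functions $s_1,\ldots,s_m$ whose differentials trivialize $T^*S$. Thus $T^*S=S\times\C^m$ has the coordinate ring
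$$A=\OO(S)[\xi_1,\ldots,\xi_m],$$
graded by the degree in $\xi$. A \textit{cone} is the zero set of a homogeneous ideal of $A$. We identify quasi-coherent sheaves on $S$ with their modules of sections. In these two sections, morphisms to $S$ are proper, but are surjective only when we say so.

\subsection{Koszul complexes}\label{Skos}
Let $Y$ be a smooth variety of dimension $n$ with a simple normal crossing divisor $E$, and let $g:Y\to S$ be proper. Put $\widehat Y=Y\times\C^m$. We suppress pull-backs of sheaves from $Y$ to $\widehat Y$. Consider the section
$$\theta=\sum_i\xi_i\,g^*ds_i$$
of $\Omega^1_Y(\log E)$ on $\widehat Y$, and its Koszul complex
$$\KK(Y,E)=\Bigl[\,\OO\xrightarrow{\theta\wedge}\Omega^1_Y(\log E)\xrightarrow{\theta\wedge}\cdots\xrightarrow{\theta\wedge}\omega_Y(E)\,\Bigr],$$
placed in degrees $0,\ldots,n$.

Take local coordinates centered at $y$ in which $E=\{z_1\cdots z_r=0\}$. A regular form $\sum c_i\,dz_i$ vanishes at $y$ as a logarithmic form if and only if $c_i(y)=0$ for all $i>r$. So $\theta$ vanishes at $(y,\xi)$ exactly when $\xi$ is critical at $y$. A Koszul complex is exact outside the zero set of its section, and $\widehat Y\to T^*S$ is proper. We obtain the following.

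\begin{lemma}\label{lsupp} For every line bundle $L$ on $Y$, the $A$-modules $\HH^p(\widehat Y,L\otimes\KK(Y,E))$ are finitely generated and supported in the cone of critical covectors of $g$.
\end{lemma}

We put $G=\HH^n(\widehat Y,\KK(Y,E))$. Giving $\Omega^p_Y(\log E)\,\xi^\alpha$ the degree $|\alpha|+n-p$ makes $G$ a graded $A$-module, with
$$G_k=0\ \mbox{ for }k<0,\qquad G_0=H^0(Y,\omega_Y(E)).$$

\subsection{Hodge modules}\label{Shodge}
Assume that $g$ is projective. Let $(M,F)$ be the filtered right $\mathcal D_S$-module underlying the mixed Hodge module
$$\mathcal H^0\,(g|_{Y\setminus E})_*\,\Q^H_{Y\setminus E}[n].$$
We index the filtration so that $F_{-1}M=0$ and $F_0M=g_*\omega_Y(E)$.

\begin{theor}[Saito]\label{thsaito}
1) There is an isomorphism of graded $A$-modules $\gr^FM\simeq G$, equal to the identity in degree $0$.
\newline 2) The module $G$ is Cohen--Macaulay, of dimension $m$ at every closed point of its support.
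\newline 3) Let $E=\varnothing$ and $S=S_0\times\C$, with coordinate $w$ on the second factor, and assume that $g(Y)\not\subset\{w=0\}$. Then $M$ has an $\OO_S$-submodule $M_-$ that contains $F_0M$, is stable under $w\partial_w$ and under the vector fields of $S_0$, and has the following property: an element of $M_-$ that lies in $F_kM$ over $\{w\ne0\}$ lies in $F_kM$.
\end{theor}

\textsc{Proof.} We indicate where these facts are found.

1) The module $\omega_Y(*E)$ with its Hodge filtration has the filtered resolution $\Omega^\bullet_Y(\log E)\otimes\mathcal D_Y$; see \cite[3.11]{Sa90} or \cite[Proposition 3.1]{MP}. Tensoring with the transfer module and passing to the associated graded gives $\KK(Y,E)[n]$. The filtered direct image under a projective morphism is strict \cite[Theorem 2.14]{Sa90}, so $\gr^F$ commutes with $\mathcal H^0$. For $E=\varnothing$ this is \cite[Lemma 15.1]{PS14}.

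2) This is \cite[Lemme 5.1.13]{Sa88}. It passes from pure to mixed Hodge modules by the weight filtration; see also \cite{PS13}.

3) Here $M$ is pure and decomposes by strict support \cite[Th\'eor\`eme 5.3.1]{Sa88}. The sheaf $F_0M=g_*\omega_Y$ has no non-zero section supported on a proper closed subset of $g(Y)$. Hence it lies in the summand $M'$ with strict support $g(Y)$. Let $M_-=V_{<0}M'$, where $V$ is the Kashiwara--Malgrange filtration along $w=0$. It has the required stability. With $j$ the inclusion of $\{w\ne0\}$, formula (3.2.3.2) of \cite{Sa88} reads
$$F_kM'=\sum_{i\geqslant0}\bigl(M_-\cap j_*j^*F_{k-i}M'\bigr)\,\partial_w^i.$$
The case $k=0$ gives $F_0M\subset M_-$, and the term $i=0$ gives the last property. $\quad\Box$

\subsection{Connectedness of supports}\label{Sconn}
For $\tau\in G_0$, let $\Lambda(\tau)\subset T^*S$ be the zero set of the annihilator of $\tau$ in $A$. It is a cone.

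\begin{lemma}\label{lconn} Let $g$ be projective and surjective, and let $0\ne\tau\in G_0$.
\newline 1) The cone $\Lambda(\tau)$ has pure dimension $m$.
\newline 2) Suppose that $\Lambda(\tau)=\Lambda'\cup\Lambda''$, where $\Lambda'$ and $\Lambda''$ are cones, $\dim(\Lambda'\cap\Lambda'')\leqslant m-2$, and $\Lambda''$ does not dominate $S$. Then $\Lambda(\tau)=\Lambda'$.
\end{lemma}

\textsc{Proof.} 1) By Theorem \ref{thsaito}.2, all associated primes of $G$ have dimension $m$. Hence so do those of its submodule $A\tau$.

2) Let $I'$ and $I''$ be the ideals of the two cones. The zero set of $I'+I''$ has codimension at least two in the support of the Cohen--Macaulay module $G$. Therefore the local cohomology $H^1_{I'+I''}(G)$ vanishes, and the Mayer--Vietoris sequence gives a surjection
$$H^0_{I'}(G)\oplus H^0_{I''}(G)\longrightarrow H^0_{I'\cap I''}(G).$$
The target contains $\tau$. So $\tau=\tau'+\tau''$, where $\tau'$ is killed by a power of $I'$ and $\tau''$ by a power of $I''$. The ideals are homogeneous, so we may take $\tau',\tau''\in G_0$.

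Since $\Lambda''$ does not dominate $S$, the ideal $I''$ contains a non-zero function on $S$. But $G_0=H^0(Y,\omega_Y(E))$ is torsion-free over $\OO(S)$. Thus $\tau''=0$, and $\tau$ is killed by a power of $I'$. $\quad\Box$

\section{The cone of a pluricanonical form}
In Sections \ref{Supper} and \ref{Slower} we define the cone of a root of a pluricanonical form and bound it from both sides by critical covectors of $f$. Sections \ref{Sdom} and \ref{Shyp} sharpen the upper bound when $D=\varnothing$; they are needed only for Theorems \ref{thdom} and \ref{thtang}.

Fix a proper morphism $f:X\to S$, divisors $D$ and $\Delta$ as in the introduction, and a non-zero section $\sigma$ of $\OO_X(N(K_X+\Delta))$. We regard $\sigma$ as a rational $N$-canonical form.

\subsection{Roots and the upper bound}\label{Supper}
\begin{defin} A \textit{root} of $\sigma$ is a triple $(Y,\pi,\tau)$ with the following properties. The variety $Y$ is smooth and $\pi:Y\to X$ is a generically finite surjective morphism. The composite $g=f\circ\pi$ is projective, and $E=(\pi^{-1}D)_{\rm red}$ is a simple normal crossing divisor. Finally, $\tau$ is a rational $n$-form on $Y$ with $\tau^N=\pi^*\sigma$.
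\end{defin}

Roots exist. Write $\sigma=\phi\,\eta^N$ with $\eta$ a rational $n$-form, adjoin an $N$-th root of $\phi$ to the function field of $X$, normalize $X$ in this field, and apply Chow's lemma and resolution of singularities. We impose no condition on the singular fibers of $g$.

Let $U$ be an affine neighborhood of a point $x\in X$ with \'etale coordinates $z_1,\ldots,z_n$ vanishing at $x$, in which the components of $D$ are $D_i=\{z_i=0\}$, $i\leqslant r$. The form
$$\ell=\frac{dz_1}{z_1}\wedge\ldots\wedge\frac{dz_r}{z_r}\wedge dz_{r+1}\wedge\ldots\wedge dz_n$$
generates $\omega_X(D)$ on $U$. On $\pi^{-1}U$ we have
\begin{equation}\label{eqt}
\tau=t\cdot\pi^*\ell,\qquad t^N=\pi^*\Bigl(u\prod_{i\leqslant r}z_i^{N(1-a_i)}\Bigr).
\end{equation}
Here $u$ is regular on $U$, and $u(x)\ne0$ if and only if $\sigma$ does not vanish at $x$ as a section of $\OO_X(N(K_X+\Delta))$. Since $a_i\leqslant1$ and $Y$ is normal, $t$ is regular. Therefore $\tau\in H^0(Y,\omega_Y(E))=G_0$, and the cone $\Lambda(\tau)$ is defined.

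\begin{utver}\label{upper} For every root, $\Lambda(\tau)\subset\Sigma(f)$.
\end{utver}

\textsc{Proof.} Put $L=\omega_X(D)$. The rule $\ell^{-1}\otimes\alpha\mapsto t\,\pi^*\alpha$ does not depend on the choice of $\ell$ and commutes with $\theta\wedge$. So it defines a morphism of complexes $L^{-1}\otimes\KK(X,D)\to\pi_*\KK(Y,E)$, and hence an $A$-linear map
$$\HH^n(\widehat X,L^{-1}\otimes\KK(X,D))\longrightarrow G.$$
This map sends the class of the global section $\ell^{-1}\otimes\ell$ to $\tau$. Its source is supported in $\Sigma(f)$ by Lemma \ref{lsupp}. $\quad\Box$

\subsection{The lower bound}\label{Slower}
\begin{utver}\label{lower} If $\sigma$ does not vanish at $x$ and $\xi$ is critical at $x$, then $(f(x),\xi)\in\Lambda(\tau)$ for every root.
\end{utver}

\textsc{Proof.} Shrink $U$ so that $u$ is invertible, and put $U'=\pi^{-1}U$. We construct a trace map from the Koszul complex of $U'$ to that of $U$ that sends $\tau$ to a generator.

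\textbf{I.} By (\ref{eqt}), the $N$-th power of $t^{-1}\pi^*(z_1\cdots z_r)$ is $\pi^*(u^{-1}\prod z_i^{Na_i})$. All $a_i$ are positive, so $t^{-1}\pi^*(z_1\cdots z_r)$ is regular on $U'$ and vanishes on every component of $E\cap U'$. Hence $\alpha\mapsto t^{-1}\pi^*\alpha$ defines a morphism of complexes on $\widehat U$,
$$J:\ \KK(U,D)(-D)\longrightarrow R\pi_*\bigl(\KK(U',E)(-E)\bigr).$$

\textbf{II.} The pairing
$$\Omega^p_Y(\log E)(-E)\otimes\Omega^{n-p}_Y(\log E)\longrightarrow\omega_Y$$
is perfect, and $\theta\wedge$ is self-adjoint up to sign. So the $\omega_Y$-dual of $\KK(U',E)(-E)$ is $\KK(U',E)[n]$, and the same holds on $U$. The map $\widehat U'\to\widehat U$ is a flat base change of the proper map $\pi$, and $\pi^!\omega_X=\omega_Y$. Applying $R\mathcal Hom(\,\cdot\,,\omega_X)$ to $J$ and using Grothendieck duality, we get a morphism
$$T:\ R\pi_*\KK(U',E)\longrightarrow\KK(U,D)$$
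in the derived category of $\OO_{\widehat U}$-modules.

The morphism $J$ is compatible with the projections of the two complexes to their terms of degree $0$. Dually, $T$ is compatible with the inclusions of the terms of degree $n$. On these terms it induces the dual of $\phi\mapsto t^{-1}\pi^*\phi$, which is
$$\pi_*\omega_Y(E)\longrightarrow\omega_X(D),\qquad\beta\longmapsto\Tr(t^{-1}\beta).$$
This formula can be checked on the open set over which $\pi$ is finite and \'etale. In particular, $T$ sends the class of $\tau$ to the class of $\Tr(\pi^*\ell)=(\deg\pi)\,\ell$.

\textbf{III.} The variety $\widehat U$ is affine, so
$$\HH^n(\widehat U,\KK(U,D))=\bigl(\OO(\widehat U)/I\bigr)\cdot\ell,$$
where $I$ is generated by the coefficients of $\theta$. Restriction to $\widehat U'$, followed by $T$, is thus an $A$-linear map $G\to\OO(\widehat U)/I$ that sends $\tau$ to the non-zero constant $\deg\pi$. Every element of $A$ that annihilates $\tau$ therefore pulls back into $I$. Since $\theta$ vanishes at $(x,\xi)$, every such element vanishes at $(f(x),\xi)$. $\quad\Box$

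\subsection{Dominating families}\label{Sdom}
\begin{utver}\label{pdom} Let $D=\varnothing$. Let $f':X'\to S$ be proper with $X'$ smooth, and let $\varphi:X'\dashrightarrow X$ be a dominant rational map over $S$. Then $\sigma$ has a root with $\Lambda(\tau)\subset\Sigma(f')$.
\end{utver}

\textsc{Proof.} \textbf{I.} Let $X'_0\subset X'$ be a dense open set on which $\varphi$ is a smooth morphism. Let $L\subset\Omega^n_{X'}$ be the saturated subsheaf that equals $\varphi^*\omega_X$ on $X'_0$. It is reflexive of rank one, hence a line bundle. Outside a subset of codimension two, $L$ is a subbundle, and $\varphi$ is a morphism because $f$ is proper. So the section $\varphi^*\sigma$ of $\Sym^N\Omega^n_{X'}$ defines a section $\sigma'$ of $L^N$ there, and hence on all of $X'$.

If $\ell'$ is a local generator of $L$, then $\theta\wedge\ell'=0$, because on $X'_0$ this form is a multiple of the pull-back of an $(n+1)$-form from $X$. Thus $\ell'^{-1}\otimes\ell'$ is a global cocycle of degree $n$ in $L^{-1}\otimes\KK(X',\varnothing)$.

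\textbf{II.} Choose an $n$-dimensional subvariety of $X'$ that meets $X'_0$ and dominates $X$. Enlarge its function field so that $\sigma$ acquires an $N$-th root $\tau$. Take a smooth model $Y$ of this field, projective over $S$, on which the maps $\rho:Y\to X'$ and $\pi=\varphi\circ\rho$ are morphisms. Then $(Y,\pi,\tau)$ is a root.

Locally $\tau=t'\rho^*\ell'$, where $t'^N=\rho^*(\sigma'/\ell'^N)$, so $t'$ is regular. The rule $\ell'^{-1}\otimes\alpha\mapsto t'\rho^*\alpha$ defines a morphism
$$L^{-1}\otimes\KK(X',\varnothing)\longrightarrow\rho_*\KK(Y,\varnothing)$$
that sends the cocycle of Step I to $\tau$. We conclude by Lemma \ref{lsupp}, applied to $f'$. $\quad\Box$

\subsection{Covectors over a hypersurface}\label{Shyp}
For $0\ne h\in\OO(S)$, let $\Gamma_h\subset T^*S\times\C$ be the closure of the set of triples $\bigl(p,\ \lambda\,\frac{dh}{h}(p),\ \lambda\bigr)$ with $h(p)\ne0$ and $\lambda\in\C$. The Zariski and classical closures agree, because this set is constructible.

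\begin{utver}\label{phyp} Let $D=\varnothing$, and let $f$ be surjective and smooth over $\{h\ne0\}$. If $\sigma$ does not vanish at $x$ and $\xi$ is critical at $x$, then $(f(x),\xi,0)\in\Gamma_h$.
\end{utver}

\textsc{Proof.} Consider $\tilde f=(f,h\circ f):X\to S\times\C$. Let $w$ be the new coordinate and $\eta$ the dual one. Take a root of $\sigma$, and form $G$, $M$ and $\Lambda(\tau)$ over $S\times\C$. The covector $(\xi,\eta)=(\xi,0)$ is critical for $\tilde f$ at $x$, so it lies in $\Lambda(\tau)$ by Proposition \ref{lower}.

The ideal of $\Gamma_h$ is homogeneous in $(\xi,\lambda)$ and contains no non-zero element of degree $0$. Let $R(s,\xi,\lambda)$ be a homogeneous element of it, of degree $k>0$, and put
$$\tilde R=R(s,\xi,-w\eta).$$
Over $\{w\ne0\}$, the cone $\Sigma(\tilde f)$ is given by $w=h(s)$ and $\xi+\eta\,dh=0$, that is, $\xi=-w\eta\,dh/h$. So $\tilde R$ vanishes on it. By Proposition \ref{upper} and the Nullstellensatz, there is an $e>0$ such that the element $\tilde R^e\tau$ of $G$ vanishes over $\{w\ne0\}$.

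Choose a differential operator $\mathcal R$ of order $ke$ with symbol $\tilde R^e$ that is a polynomial in the $\partial_{s_i}$ and $w\partial_w$ with coefficients in $\OO(S)$. By Theorem \ref{thsaito}.3, we have $\tau\in M_-$, hence $\tau\mathcal R\in M_-$. By Theorem \ref{thsaito}.1, the element $\tau\mathcal R$ lies in $F_{ke-1}M$ over $\{w\ne0\}$. So it lies in $F_{ke-1}M$, which means that $\tilde R^e\tau=0$ in $G$.

Thus $\tilde R$ vanishes on all of $\Lambda(\tau)$. Evaluating at the covector $(\xi,0)$ gives $R(f(x),\xi,0)=0$. $\quad\Box$

\section{Proofs of the main results}\label{Sproofs}
Section \ref{Sgen} proves the theorems of the introduction and Corollary \ref{corflat}. Sections \ref{Srat} and \ref{Ssys} prove the other corollaries, and Section \ref{Sex} contains the examples. Each statement can be checked on an open cover of $S$, so we take $S$ to be as in Section 2.

\subsection{General case}\label{Sgen}
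\textsc{Proof of Theorems \ref{thfree} and \ref{thpure}.} Let $x$ be a free critical point, and suppose that $f(x)$ lies on no component of $B$ of codimension one. After shrinking $S$, we have $\dim B\leqslant m-2$, and there is a section $\sigma$ that does not vanish at $x$. Take a root of $\sigma$.

By Proposition \ref{upper}, we have $\Lambda(\tau)=\Lambda'\cup\Lambda''$, where $\Lambda'$ is the part of $\Lambda(\tau)$ in the zero section and $\Lambda''$ is the part over $B$. Their intersection has dimension at most $m-2$. By Lemma \ref{lconn}.2, the cone $\Lambda(\tau)$ lies in the zero section. But it contains a non-zero covector at $f(x)$, by Proposition \ref{lower}. This contradiction proves Theorem \ref{thfree}. Theorem \ref{thpure} is the case in which all points are free. $\quad\Box$

\medskip
\textsc{Proof of Theorem \ref{thcone}.} 1) Choose finitely many non-zero sections $\sigma$ without a common zero, and a root of each. By Propositions \ref{upper} and \ref{lower}, the cone $\Sigma$ is the union of the corresponding cones $\Lambda(\tau)$. It has pure dimension $m$ by Lemma \ref{lconn}.1.

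For a stratum $Z$ of $X$, consider the set of pairs $(x,\xi)$ with $x\in Z$ and $\xi$ critical at $x$. The tautological $1$-form of $T^*S$ pulls back to zero on every smooth subvariety of this set, because $\xi$ annihilates $df(T_xZ)$. By generic smoothness, the tautological form vanishes on the smooth part of $\Sigma$. So the components of $\Sigma$ are Lagrangian cones, that is, conormal varieties.

2) Each $\Lambda(\tau)$ is a union of components of $\Sigma$, and it contains the zero section by Proposition \ref{lower}. Let $\Lambda'$ be the union of those of its components that are joined to the zero section by a chain of the required kind inside $\Lambda(\tau)$. Let $\Lambda''$ be the union of the others. Then $\dim(\Lambda'\cap\Lambda'')\leqslant m-2$, and $\Lambda''$ lies over $B$. Lemma \ref{lconn}.2 gives $\Lambda(\tau)=\Lambda'$. $\quad\Box$

\medskip
\textsc{Proof of Theorem \ref{thtang}.} The first assertion is Proposition \ref{phyp}. If $v(h)=ah$, then every covector $\xi$ that is critical at $x$ satisfies
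$$\langle\xi,v\rangle=\lim\lambda_j\,a(p_j)=0.$$
These covectors form the annihilator of the image of $df_x$, so this image contains $v(f(x))$. $\quad\Box$

\medskip
\textsc{Proof of Corollary \ref{corflat}.} Apply Theorem \ref{thtang} to a local reduced equation $h$ of $B$. Near $s$, every critical covector over $B$ is then a multiple of $dh$, which is the first assertion.

Complete $h$ to analytic coordinates $h,y_2,\ldots,y_m$ near $s$. The map $q=(y_2,\ldots,y_m)\circ f$ is a submersion, with fibers of dimension $n-m+1$. Suppose that a fiber of $f$ has a component of this dimension. Then that component is a compact connected component of a fiber of $q$. The neighboring fibers of $q$ have compact components that fill an open subset of $X$, and $h\circ f$ is constant on each of them. So $df$ has rank $m-1$ on an open set, which contradicts generic smoothness. Thus $f$ is equidimensional, and it is flat because $X$ and $S$ are smooth. $\quad\Box$

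\medskip
\textsc{Proof of Theorem \ref{thdom}.} Let $\xi$ be critical for $f$ at $x$. Choose $\sigma$ that does not vanish at $x$, and take the root given by Proposition \ref{pdom}. By Proposition \ref{lower}, we have $(f(x),\xi)\in\Lambda(\tau)\subset\Sigma(f')$. $\quad\Box$

\subsection{Rational curves}\label{Srat}
\textsc{Proof of Corollary \ref{corrat}.} Suppose first that the components of a very general fiber are uniruled. Then $X$ is dominated by a family of rational curves contracted by $f$. A general member has negative $K_X$-degree, so Part 1 is vacuous. Limits of these curves pass through every point of $X$ and have rational components, which gives Part 2.

Otherwise, let $X\to S'\to S$ be the Stein factorization. A very general fiber of $X\to S'$ has a good minimal model, and the relative canonical ring is finitely generated \cite{BCHM}. By \cite[Theorem 2.12 and Corollary 2.9]{HX}, a $K_X$-minimal model program over $S'$ with scaling of an ample divisor,
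$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_k,$$
terminates with $K_{X_k}$ semiample over $S'$, and hence over $S$. If $K_X$ is nef over $S$, then $k=0$, and Part 1 follows from Theorem \ref{thpure}.

For Part 2, let $x$ lie on no rational curve contracted by $f$. We claim that every map $X\dashrightarrow X_i$ is an isomorphism near $x$. Suppose that this holds for $i$. The exceptional locus of the next extremal contraction is covered by contracted rational curves \cite{Kaw}. None of them passes through the image of $x$, since its strict transform would pass through $x$. So the claim holds for $i+1$. Pluricanonical forms on $X_k$ are regular on $X$, and therefore $x$ is free. Theorem \ref{thfree} completes the proof. $\quad\Box$

\subsection{Systems of equations and bifurcation sets}\label{Ssys}
\textsc{Proof of Corollary \ref{corsys}.} Let $X=\{(p,v)\,|\,v(p)=0\}\subset P\times V$. This is the total space of the kernel of the surjection $\OO_P\otimes V\to\EE$, so it is smooth. The pull-back $D$ of $D_P$ has simple normal crossings, and $K_X+D$ is the pull-back of $K_P+D_P+\det\EE$. The projection $f:X\to V$ is proper and dominant, hence surjective.

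If $Z$ is the stratum of $P$ through $p$, then the stratum of $X$ through $(p,v)$ has the tangent space
$$\{(\dot p,\dot v)\in T_pZ\oplus V\ |\ d_pv(\dot p)+\dot v(p)=0\}.$$
Since $V$ generates $\EE_p$, this space surjects onto $V$ if and only if $d_pv:T_pZ\to\EE_p$ is surjective. So $B$ is the set of degenerate sections, and Theorem \ref{thpure} applies with $\Delta=D$. $\quad\Box$

\medskip
\textsc{Proof of Corollary \ref{corbif}.} 1) Outside $B$, the morphism $f$ is a proper submersion on the normal crossing stratification, so $X\setminus D\to S$ is locally trivial there.

Conversely, suppose that it is locally trivial over a classical open set $S^\circ$. Take $\Delta=D$ and $N=1$, so that $(X,{\rm id},\sigma)$ is a root of any non-zero section $\sigma$ of $\omega_X(D)$. The higher direct images of the constant sheaf on $X\setminus D$ are locally constant on $S^\circ$. Hence $M$ is a flat connection there, and its characteristic variety, which is the support of $G$, lies in the zero section over $S^\circ$. Every point of $X$ admits a section $\sigma$ that does not vanish at it. By Proposition \ref{lower}, there are no critical points over $S^\circ$. So the bifurcation set is $B$, which is a hypersurface by Theorem \ref{thpure}.

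2) Write the torus as $T_1\times T_2$, and let the sch\"on subvariety $Z$ be projected to $T_2$. Choose a smooth projective fan in which both the tropicalization of $Z$ and the real cocharacter space of $T_1$ are unions of cones. The closure $\overline Z$ in the corresponding toric variety is smooth and transversal to the orbits; see \cite{Te} and \cite[Theorem 1.5]{LQ}. Its boundary is therefore a simple normal crossing divisor, and its logarithmic cotangent bundle is generated by the invariant forms of the torus.

The cones lying in the cocharacter space of $T_1$ define an open toric subvariety $P_1\times T_2$, with $P_1$ projective. The variety $X=\overline Z\cap(P_1\times T_2)$ is projective and surjective over $T_2$. With $D=X\setminus Z$, Part 1 applies. $\quad\Box$

\subsection{Examples}\label{Sex}
The first example is a simple counterexample to unrestricted purity, in the same dimensions as that of \cite{Ra}.

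\begin{exa}\label{exblow} Let $F$ be a smooth projective surface containing a curve $C\simeq\PP^1$; for instance, $F$ may be of general type. Regard the points of $C$ as lines through the origin of $\C^2$, and let $X$ be the blow-up of $F\times\C^2$ along the smooth surface $\{(p,s)\,|\,p\in C,\ s\in p\}$. Over $\C^2\setminus0$ we blow up a section, so $f:X\to\C^2$ is smooth there. The central fiber is the union of $F$ and a ruled surface, glued along $C$. Thus $f$ is flat and $B=\{0\}$. The critical points form the rational curve $C$, in agreement with Corollary \ref{corrat}.
\end{exa}

\begin{exa}\label{expf} Let $Q_0,Q_1,Q_2$ be skew-symmetric $5\times5$ matrices of quadratic forms on $\PP^8$, general subject to the condition that $Q_0$ vanishes at a point $p$. Let $X\subset\PP^8\times\C^2$ be the locus where $Q_0+s_1Q_1+s_2Q_2$ has rank at most two, and let $f$ be the projection to $\C^2$. We work over a neighborhood of the origin. The Pfaffian resolution gives $\omega_X=\OO(-9+10)$, which is relatively ample.

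Near $(p,0)$, the ten entries of the matrix are local coordinates. In them $X$ is the affine cone over the Grassmannian ${\rm Gr}(2,5)$, a terminal Gorenstein singularity, and $s_1,s_2$ have general linear parts. The dual variety of ${\rm Gr}(2,5)$ has codimension three, so a general pencil of hyperplanes misses it. Hence $f$ is smooth on a punctured neighborhood of $(p,0)$. By Bertini's theorem, it is smooth at the other points of the central fiber. So the origin is an isolated point of the set of singular fibers.
\end{exa}

\begin{rem} For log canonical total spaces, purity can fail only at singular points of $X$, as it does in Example \ref{expf}. Indeed, let $X$ be log canonical with $K_X$ semiample over $S$, and let $f$ be smooth over the complement of a closed subset of codimension at least two. Take a log resolution that is an isomorphism over the smooth locus of $X$, and let $\Delta$ be its reduced exceptional divisor. The discriminant of this pair has codimension at least two, and all smooth points of $X$ are free. By Theorem \ref{thfree}, the morphism $f$ is smooth at every smooth point of $X$.

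The singularity in Example \ref{expf} is not a complete intersection. We do not know whether purity holds for all generically smooth flat projective families of local complete intersections with ample dualizing sheaf over a smooth base.
\end{rem}

\end{document}
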